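\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\trdeg}{tr.deg}
\DeclareMathOperator{\Vect}{Vect}

\def\KK{{\mathbb K}}
\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\PP{{\mathbb P}}
\def\AA{{\mathbb A}}
\def\GG{{\mathbb G}}
\def\OO{\mathcal{O}}
\def\HH{\mathcal{H}}
\def\bF{\mathbf{F}}
\def\bK{\mathbf{K}}
\def\bI{\mathbf{I}}
\def\mm{\mathfrak{m}}
\def\pp{\mathfrak{p}}
\def\quot{/\!\!/}

\begin{document}
\title[Vector bundles and torus actions]{On vector bundles over smooth affine varieties with a torus action}
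\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a torus $T$ act on a smooth affine variety $X$, and put $d=\dim X\quot T$. We prove that every vector bundle on $X$ of rank greater than $d$, equivariant or not, has a nowhere vanishing section and is determined by its stable class. In particular, all vector bundles on a smooth affine $T$-variety of complexity one are sums of line bundles. If $X$ is an acyclic complex variety and $d\le 2$, then all vector bundles on $X$ are trivial.
\end{abstract}

\maketitle

\section{Introduction}

We work over an algebraically closed field $\KK$, and all varieties are irreducible. Let $X$ be an affine variety and $E$ a vector bundle on $X$ of rank greater than $\dim X$. By a theorem of Serre~\cite{Se}, the trivial line bundle $\OO_X$ is a direct summand of $E$. By a theorem of Bass~\cite{Ba}, the bundle $E$ is determined by its class in $K_0(X)$.

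Much more is true for some varieties with a large torus of automorphisms. All vector bundles on an affine space are trivial by Quillen~\cite{Q} and Suslin~\cite{Su}, and Gubeladze~\cite{Gu} extended this to affine toric varieties. For a product $Y\times\AA^m\times\GG_m^n$ with $Y$ affine, Serre's theorem holds with the dimension of $Y$ as the bound~\cite{BR,BLR}.

Let an algebraic torus $T$ act on $X$. The codimension $c(X)$ of a general orbit is called the complexity of the action, so that toric varieties have complexity zero. The next class, complexity one, contains all curves, the surfaces $xy=p(z)$, the group $SL_2$, and varieties of every dimension that are not products of the above form. Ilten and S\"u{\ss}~\cite{IS} described equivariant vector bundles on $T$-varieties and studied when they split. The following problem goes back to their work: is \emph{every} vector bundle on a smooth affine $T$-variety of complexity one a sum of line bundles, and hence equivariant? The difficulty is that the torus need not act on the bundle a priori.

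We solve this problem as a special case of a result on arbitrary torus actions. Let $X\quot T=\Spec\KK[X]^T$ be the categorical quotient. Its dimension is at most $c(X)$.

\begin{theorem}\label{main}
Let $X$ be a smooth affine variety with an action of a torus $T$, and let $E$ be a vector bundle on $X$ of rank greater than $\dim X\quot T$. Then
\begin{enumerate}
\item[(i)] $E\cong E_0\oplus\OO_X$ for some vector bundle $E_0$;
\item[(ii)] if $E\oplus P\cong E'\oplus P$ for vector bundles $E'$ and $P$, then $E\cong E'$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{one}
Let $X$ be a smooth affine $T$-variety of complexity one. Every vector bundle $E$ of rank $r\ge1$ on $X$ is isomorphic to $\det E\oplus\OO_X^{r-1}$. In particular, $E$ admits a $T$-equivariant structure.
\end{corollary}

Both bounds in Theorem~\ref{main} are sharp, see Example~\ref{sharp}. Smoothness cannot be replaced by normality. Indeed, the affine cone over a smooth complex plane curve of degree at least four has complexity one and trivial Picard group, but it carries bundles that are not stably trivial~\cite{Sr}.

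Theorem~\ref{main} is deduced from a vanishing theorem. The sheaves that occur in it are recalled in Section~\ref{prel}.

\begin{theorem}\label{van}
Let $X$ be a smooth affine $T$-variety and $\bF$ a strictly $\AA^1$-invariant sheaf. Then $H^i(X,\bF)=0$ for $i>\dim X\quot T$. In particular, the Chow groups $\CH^i(X)$ vanish in this range.
\end{theorem}

The passage from vanishing to vector bundles is the obstruction theory of Morel~\cite{Mo}, together with the representability theorem of~\cite{Mo,AHW}. The latter relies on the work of Quillen, Suslin and Lindel, so we do not obtain new proofs of their results. Vanishing below the dimension was used in this way for split quadrics by Asok, Doran and Fasel~\cite{AF1,ADF}. Our contribution is to derive it from a torus action. We localize $\KK[X]$ at a point of the quotient, choose homogeneous parameters, and remove them one at a time. If the weight of a parameter depends linearly on the other weights, then its zero set has smaller complexity. Otherwise the parameter is a polynomial variable.

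Section~\ref{acyc} concerns the generalized Serre question, which asks whether vector bundles on smooth contractible complex affine varieties are trivial \cite[Question~6]{AO}. Koras and Russell asked this for their threefolds with a $\CC^*$-action \cite[Question~7.12]{KR}. For threefolds of the first kind it was answered by Murthy~\cite{Mur}, for the second kind by Hoyois, Krishna and {\O}stv{\ae}r~\cite{HKO}, and for all of them by Liu and Roy~\cite{LR}. Theorem~\ref{serre} gives a positive answer in every dimension, for all acyclic $T$-varieties with $\dim X\quot T\le2$.

\section{Preliminaries}\label{prel}

Let $M$ be the character lattice of $T$. An action of $T$ on an affine variety $X$ amounts to an $M$-grading of $\KK[X]$. The degrees of nonzero homogeneous elements are called weights. If they generate a group of rank $\rho$, then
$$
c(X)=\dim X-\rho=\trdeg_\KK\KK(X)^T .
$$
The following standard construction reduces the complexity to the dimension of the quotient.

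\begin{lemma}\label{core}
Let $X$ be a smooth affine $T$-variety. There is a smooth closed $T$-stable subvariety $X'\subseteq X$ such that $X'\quot T=X\quot T$ and $\KK(X')^T=\KK(X\quot T)$. Moreover, there is a morphism $h\colon\AA^1\times X\to X$ such that $h(1,\cdot)$ is the identity and $h(0,\cdot)$ is a retraction onto $X'$.
\end{lemma}

\begin{proof}
The weights span a polyhedral cone $\omega\subseteq M\otimes\QQ$. Put $\omega_0=\omega\cap(-\omega)$, and choose $\lambda\colon M\to\ZZ$ that is zero on $\omega_0$ and positive on $\omega\setminus\omega_0$. The $\ZZ$-grading of $\KK[X]$ given by $\lambda$ is non-negative, so the corresponding action of $\GG_m$ extends to a morphism $h\colon\AA^1\times X\to X$. The map $h(0,\cdot)$ retracts $X$ onto the fixed point scheme $X'$, which is smooth. The algebra $\KK[X']$ is identified with the subalgebra $\bigoplus_{u\in\omega_0}\KK[X]_u$. Hence $X'$ is irreducible, $X'\quot T=X\quot T$, and the weights of $X'$ span $\omega_0$ as a cone.

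An element of $\KK(X')^T$ has the form $f/g$ with $f,g$ homogeneous of the same degree $u$. Since $\omega_0$ is a linear space, there is a nonzero homogeneous $g'\in\KK[X']$ of degree $-mu$ for some $m\ge1$. Then $f/g=fg^{m-1}g'/(g^mg')$ is a quotient of two invariants.
\end{proof}

A Nisnevich sheaf $\bF$ of abelian groups on smooth $\KK$-schemes is called \emph{strictly $\AA^1$-invariant} if $H^i(V,\bF)\to H^i(V\times\AA^1,\bF)$ is bijective for all $i$ and all smooth $V$. Examples are $\GG_m$ and the sheaves $\bK^M_j$ and $\bK^{MW}_j$ of Milnor and Milnor--Witt $K$-theory. One has $H^j(V,\bK_j^M)=\CH^j(V)$. We use two properties of such sheaves, both given by the Rost--Schmid resolution \cite[Chapter~5]{Mo}.

\begin{enumerate}
\item[(S1)] The Nisnevich and Zariski cohomology groups of a smooth variety with coefficients in $\bF$ coincide.
\item[(S2)] There is a strictly $\AA^1$-invariant sheaf $\bF_{-1}$ such that for every smooth principal divisor $W$ in a smooth variety $V$ there are exact sequences
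$$
H^{i-1}(W,\bF_{-1})\to H^i(V,\bF)\to H^i(V\setminus W,\bF)\to H^i(W,\bF_{-1}).
$$
\end{enumerate}

If $\GG_m$ acts on $\bF$ and $L$ is a line bundle on $V$, then twisting by the $\GG_m$-torsor of $L$ gives a sheaf $\bF(L)$ on $V$. It is isomorphic to $\bF$ on every open subset where $L$ is trivial. Property (S1) is local in the Zariski topology, so it also holds for $\bF(L)$.

Let us call a $\KK$-algebra $A$ \emph{admissible} if it is a regular domain essentially of finite type. Then $A$ is the direct limit of the algebras $\KK[V_\alpha]$ for a filtered system of principal open subsets $V_\alpha$ of a smooth affine variety. We put $H^i(A,\bF)=\varinjlim H^i(V_\alpha,\bF)$. By (S1), this is the Zariski cohomology of $\Spec A$ with coefficients in the restriction of $\bF$. Denote by $\cd A$ the least integer $e$ such that $H^i(A,\bF)=0$ for all $i>e$ and all strictly $\AA^1$-invariant $\bF$.

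\begin{lemma}\label{rules}
Let $A$ be an admissible algebra.
\begin{enumerate}
\item[(a)] We have $\cd A\le\dim A$.
\item[(b)] If $x\in A$ is nonzero and $A/(x)$ is admissible, then
$$
\cd A\le\max\{\cd A[x^{-1}],\ \cd(A/(x))+1\}.
$$
\item[(c)] We have $\cd A[t]\le\cd A$ and $\cd A[t,t^{-1}]\le\cd A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is Grothendieck's vanishing theorem. In (b), the element $x$ defines a smooth divisor in every sufficiently small $V_\alpha$, and we pass to the limit in (S2). The first inequality in (c) is the invariance of $\bF$. The second follows from the exact sequence
$$
H^i(A[t],\bF)\to H^i(A[t,t^{-1}],\bF)\to H^i(A,\bF_{-1}),
$$
which is again a limit of the sequences (S2).
\end{proof}

We now state the results on vector bundles that we need. Let $\Vect_r(X)$ be the set of isomorphism classes of rank $r$ bundles on $X$, and let $[X,\mathcal B]$ be the set of morphisms in the $\AA^1$-homotopy category. For smooth affine $X$ there is a natural bijection
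\begin{equation}\label{rep}
\Vect_r(X)=[X,BGL_r],
\end{equation}
see \cite[Theorem~1]{AHW}. In particular, restriction to the subvariety $X'$ of Lemma~\ref{core} gives a bijection $\Vect_r(X)\to\Vect_r(X')$.

\begin{proposition}[{\cite[Chapter~6 and Appendix~B]{Mo}, \cite[Section~6]{AF2}}]\label{obs}
Let $\mathcal E\to\mathcal B$ be a morphism of pointed $\AA^1$-connected spaces with $\pi_1^{\AA^1}(\mathcal B)=\GG_m$, whose $\AA^1$-homotopy fiber is $\AA^1$-simply connected. The homotopy sheaves $\pi_i$, $i\ge2$, of the fiber are strictly $\AA^1$-invariant and carry an action of $\GG_m$. Let $X$ be a smooth variety, $\xi\in[X,\mathcal B]$, and $L$ the line bundle determined by $\xi$.
\begin{enumerate}
\item[(a)] If $H^{i+1}(X,\pi_i(L))=0$ for all $i\ge2$, then $\xi$ has a preimage in $[X,\mathcal E]$.
\item[(b)] If $H^{i}(X,\pi_i(L))=0$ for all $i\ge2$, then $\xi$ has at most one preimage.
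\end{enumerate}
\end{proposition}

We apply this to two fiber sequences, see \cite[Chapters~6--8]{Mo}:
\begin{gather}
\AA^r\setminus\{0\}\to BGL_{r-1}\to BGL_r,\qquad r\ge3,\label{f1}\\
BSL_r\to BGL_r\to B\GG_m,\qquad r\ge2.\label{f2}
\end{gather}
They correspond to adding $\OO_X$ and to taking the determinant. In~\eqref{f1} we have $\pi_i=0$ for $i\le r-2$. In~\eqref{f2} the fiber is $\AA^1$-simply connected, and $\pi_2$ is $\bK_2^{MW}$ for $r=2$ and $\bK_2^M$ for $r\ge3$.

\section{Local description over the quotient}\label{loc}

Let $X$ be a smooth affine $T$-variety and $Y=X\quot T$. Throughout this section we fix a point $y$ of the scheme $Y$, not necessarily closed, and denote by $s$ the dimension of its closure. The algebra
$$
A=\KK[X]\otimes_{\KK[Y]}\OO_{Y,y}
$$
is admissible and $M$-graded. It has the same weights as $\KK[X]$, and its component of degree zero is the local ring $\OO_{Y,y}$.

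\begin{lemma}\label{star}
\begin{enumerate}
\item[(a)] The algebra $A$ has a largest proper homogeneous ideal $\mm$. It is prime, and all homogeneous elements outside $\mm$ are invertible.
\item[(b)] For a finitely generated graded $A$-module $N$, the map $N\to N_\mm$ is injective.
\item[(c)] The algebra $A$ is factorial.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The degree zero part of a proper homogeneous ideal lies in the maximal ideal of $\OO_{Y,y}$. So the sum $\mm$ of all such ideals is proper, and a homogeneous element outside $\mm$ generates the unit ideal. In particular, a product of two such elements is outside $\mm$. Since $M$ is a lattice, $\mm$ is prime.

(b) The associated primes of $N$ are homogeneous, hence contained in $\mm$.

(c) After inverting all nonzero homogeneous elements, $A$ becomes a Laurent polynomial ring over a field. By Nagata's theorem, the divisor class group of $A$ is generated by homogeneous primes $\pp$ of height one. Since $A_\mm$ is a regular local ring, $\pp A_\mm$ is principal. By Nakayama's lemma it is generated by a homogeneous $f\in\pp$. Applying (b) to $\pp/(f)$ gives $\pp=(f)$.
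\end{proof}

From homogeneous generators of $\mm$ we select a regular system of parameters $x_1,\ldots,x_n$ of $A_\mm$. By Lemma~\ref{star}(b), applied to $\mm/(x_1,\ldots,x_n)$, these elements generate $\mm$. Put $u_i=\deg x_i$, and let $\Lambda\subseteq M$ be the group of degrees of invertible homogeneous elements of $A$. For disjoint subsets $I,J\subseteq\{1,\ldots,n\}$ we define
$$
A(I,J)=\bigl(A/(x_j:j\in J)\bigr)[x_i^{-1}:i\in I],\qquad
\Lambda_J=\Lambda+\sum_{i\notin J}\ZZ u_i .
$$

\begin{lemma}\label{strata}
The algebra $A(I,J)$ is admissible, and its transcendence degree over $\KK$ is $\dim X-|J|$. The elements $x_i$ with $i\notin J$ are nonzero in $A(I,J)$, and all weights of $A(I,J)$ lie in
$$
\Lambda+\sum_{i\in I}\ZZ u_i+\sum_{i\notin I\cup J}\ZZ_{\ge0}u_i .
$$
\end{lemma}

\begin{proof}
It suffices to treat $R=A(\emptyset,J)$. By Lemma~\ref{star}(b), it embeds in $R_\mm$, which is a regular local ring with parameters $x_i$, $i\notin J$. Thus $(x_j:j\in J)$ is a prime ideal of height $|J|$ containing no other $x_i$. This gives the transcendence degree. The non-regular locus of $\Spec R$ is closed and stable under $T(\KK)$, so its ideal is homogeneous. This ideal is not contained in $\mm R$, hence it is the unit ideal.

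Let $f\in R$ be nonzero and homogeneous. By Krull's intersection theorem in $R_\mm$, we have $f\in\mm^kR\setminus\mm^{k+1}R$ for some $k\geq 0$. The $A/\mm$-module $\mm^kR/\mm^{k+1}R$ is generated by monomials in the $x_i$ with $i\notin J$, and the weights of $A/\mm$ lie in $\Lambda$. This proves the last claim.
\end{proof}

\begin{proposition}\label{local}
We have $\cd A\le c(X)-s$.
\end{proposition}

\begin{proof}
Put $e(J)=\dim X-|J|-\rk\Lambda_J-s$. By Lemma~\ref{strata}, the weights of $A$ generate $\Lambda_\emptyset$, so $e(\emptyset)=c(X)-s$. We prove that
\begin{equation}\label{claim}
\cd A(I,J)\le e(J)
\end{equation}
by induction on the number of indices outside $I\cup J$.

Suppose first that $I\cup J=\{1,\ldots,n\}$. All weights of $A(I,J)$ lie in $\Lambda_J$, and every element of $\Lambda_J$ is the degree of an invertible homogeneous element. Choosing such elements for a basis of $\Lambda_J$, we obtain
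$$
A(I,J)=B[t_1^{\pm1},\ldots,t_\rho^{\pm1}],\qquad \rho=\rk\Lambda_J,
$$
where $B$ is the component of degree zero. The domain $B$ is regular because $A(I,J)$ is, and it is essentially of finite type because it is a quotient of $A(I,J)$. Lifting a transcendence basis of the residue field of $y$, we get a subfield $F\subseteq\OO_{Y,y}$ of transcendence degree $s$ over $\KK$. Since $B$ is an $F$-algebra, Lemma~\ref{rules}(a),(c) gives
$$
\cd A(I,J)\le\cd B\le\dim B\le\trdeg_FB=e(J).
$$

Now take $l\notin I\cup J$ and put $J'=J\cup\{l\}$. There are two cases.

\emph{Case 1: $\rk\Lambda_{J'}=\rk\Lambda_J$.} Here $e(J')=e(J)-1$. By induction,
$$
\cd A(I\cup\{l\},J)\le e(J)\quad\text{and}\quad\cd A(I,J')\le e(J)-1.
$$
So \eqref{claim} follows from Lemma~\ref{rules}(b) with $x=x_l$.

\emph{Case 2: $\rk\Lambda_{J'}=\rk\Lambda_J-1$.} Here $e(J')=e(J)$. Choose $\lambda\colon M\to\ZZ$ that vanishes on $\Lambda_{J'}$ and is positive on $u_l$. By Lemma~\ref{strata}, the $\ZZ$-grading of $A(I,J)$ given by $\lambda$ is non-negative, and the quotient $A(I,J')$ is concentrated in degree zero. Thus every homogeneous element of positive $\lambda$-degree is divisible by $x_l$. If $C$ is the part of $\lambda$-degree zero, then induction on the degree gives $A(I,J)=\bigoplus_{k\ge0}Cx_l^k$. Hence $A(I,J)$ is a polynomial ring in $x_l$ over $C\cong A(I,J')$, and \eqref{claim} follows from Lemma~\ref{rules}(c) and the induction hypothesis.
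\end{proof}

\section{Proofs of Theorems~\ref{main} and~\ref{van}}

We first pass from the local bound to a global one, allowing twisted coefficients.

\begin{proposition}\label{global}
Let $X$ be a smooth affine $T$-variety, $L$ a line bundle on $X$, and $\bF$ a strictly $\AA^1$-invariant sheaf with a (possibly trivial) action of $\GG_m$. Then $H^i(X,\bF(L))=0$ for $i>c(X)$.
\end{proposition}

\begin{proof}
By (S1) we may use the Zariski topology. Let $\pi\colon X\to Y$ be the quotient morphism, and put $c=c(X)$ and $\mathcal R^q=R^q\pi_*\bF(L)$. Take $y$, $s$ and $A$ as in Section~\ref{loc}. By Lemma~\ref{star}(c), the bundle $L$ is trivial over the preimage of a neighborhood of $y$. So the stalk of $\mathcal R^q$ at $y$ is $H^q(A,\bF)$. By Proposition~\ref{local}, it vanishes unless $s\le c-q$.

Consequently, the closure of the support of any local section of $\mathcal R^q$ has dimension at most $c-q$. Thus $\mathcal R^q$ is a filtered union of subsheaves supported on closed subsets of dimension at most $c-q$. Cohomology of a noetherian space commutes with filtered direct limits, so Grothendieck's vanishing theorem gives $H^p(Y,\mathcal R^q)=0$ for $p+q>c$. The Leray spectral sequence of $\pi$ finishes the proof.
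\end{proof}

\begin{proof}[Proof of Theorem~\ref{van}]
Take $X'$ and $h$ from Lemma~\ref{core}. Since $\bF$ is strictly $\AA^1$-invariant, the maps $h(0,\cdot)$ and $h(1,\cdot)$ act in the same way on cohomology. Hence $H^i(X,\bF)\cong H^i(X',\bF)$. As $c(X')=\dim X\quot T$, the result follows from Proposition~\ref{global}. For Chow groups take $\bF=\bK_i^M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Put $d=\dim X\quot T$, and let $r>d$ be the rank of $E$. By Lemma~\ref{core} and~\eqref{rep}, we may replace $X$ by $X'$ and assume that $c(X)=d$.

Let $d\le1$. Then the groups in Proposition~\ref{obs}(b) for the sequence~\eqref{f2} vanish by Proposition~\ref{global}. So a bundle of positive rank is determined by its rank and its determinant. This proves (ii), and it proves (i) for $r\ge2$. If $r=1$, then $d=0$ and $\Pic(X)=H^1(X,\GG_m)=0$.

Let $d\ge2$, so that $r\ge3$. For the sequence~\eqref{f1}, the sheaf $\pi_i$ is zero unless $i+1\ge r$. Since $r>d$, all groups $H^{i+1}(X,\pi_i(L))$ vanish, and Proposition~\ref{obs}(a) gives (i). Next take any $m\ge r$ and consider~\eqref{f1} with $m+1$ in place of $r$. Now $\pi_i$ is zero unless $i\ge m$, so all groups $H^i(X,\pi_i(L))$ vanish. By Proposition~\ref{obs}(b), the map $\Vect_m(X)\to\Vect_{m+1}(X)$ is injective. Since $X$ is affine, $P$ is a direct summand of a trivial bundle, and (ii) follows.
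\end{proof}

The first claim of Corollary~\ref{one} follows by applying (i) repeatedly. The second holds because every line bundle on a normal $T$-variety admits a $T$-linearization~\cite{KKLV}.

\begin{example}
Let $X$ be the smooth hypersurface
$$
x_1^{a_1}\cdots x_m^{a_m}+y_1^{b_1}\cdots y_n^{b_n}=1,
$$
where the exponents are positive and $\gcd(a_1,\ldots,a_m)=\gcd(b_1,\ldots,b_n)=1$. The diagonal torus preserving both monomials acts with complexity one. The $x_i$ are prime elements of $\KK[X]$, and after inverting them we get a localization of a polynomial ring. Thus $X$ is factorial, and all vector bundles on $X$ are trivial.
\end{example}

\begin{example}\label{sharp}
Let $\KK=\CC$ and $d\ge2$. Consider the quadrics
$$
Q_{2d}=\Bigl\{\sum_{i=1}^dx_iy_i=z(z+1)\Bigr\},\qquad
Q_{2d+1}=\Bigl\{\sum_{i=0}^dx_iy_i=1\Bigr\},
$$
with the torus action $(x_i,y_i)\mapsto(t_ix_i,t_i^{-1}y_i)$. In both cases the quotient is $\AA^d$.

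The subvariety $Z=\{x_1=\cdots=x_d=z=0\}$ generates $\CH^d(Q_{2d})\cong\ZZ$, and $c_d(\OO_Z)=\pm(d-1)!\,[Z]$. By Theorem~\ref{main}(i), the class of $\OO_Z$ is represented, up to trivial bundles, by a bundle of rank $d$. Its top Chern class is nonzero, so it has no nowhere vanishing section.

On $Q_{2d+1}$, the kernel of the row $(x_0,\ldots,x_d)$ is a stably trivial bundle of rank $d$, and it is not trivial~\cite{Ra}. So neither part of Theorem~\ref{main} extends to rank $d$.
\end{example}

\section{Acyclic varieties}\label{acyc}

In this section $\KK=\CC$. A variety is called acyclic if it has the integral homology of a point.

\begin{theorem}\label{serre}
Let $X$ be a smooth acyclic affine variety with an action of a torus $T$ such that $\dim X\quot T\le2$. Then every vector bundle on $X$ is trivial.
\end{theorem}

The subvariety $X'$ of Lemma~\ref{core} is a deformation retract of $X$ and has the same vector bundles. So from now on we assume that $\KK(X)^T=\KK(X\quot T)$, and hence $c(X)\le2$. We also assume that $T$ acts effectively.

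Fix a prime $p$. Let $\HH^j$ be the sheaf associated with $V\mapsto H^j_{\text{\'et}}(V,\ZZ/p)$. It is strictly $\AA^1$-invariant. Put $h^j(V)=H^0(V,\HH^j)$. We use the following facts from Bloch--Ogus theory for a smooth variety $V$, see~\cite{BO,CT}.

\begin{enumerate}
\item[(B1)] There is a spectral sequence $E_2^{i,j}=H^i(V,\HH^j)\Rightarrow H^{i+j}(V,\ZZ/p)$ with $E_2^{i,j}=0$ for $i>j$ and $E_2^{j,j}=\CH^j(V)/p$. In particular, $h^1(V)=H^1(V,\ZZ/p)$, and $h^2(V)$ is the cokernel of the injection $\Pic(V)/p\to H^2(V,\ZZ/p)$.
\item[(B2)] The group $h^j(V)$ vanishes for $j>\dim V$ and embeds in $h^j$ of any nonempty open subset. It does not change if we remove a closed subset of codimension at least two, or pass to the total space of a vector bundle.
\item[(B3)] For a smooth divisor $W\subset V$, the sequence $h^j(V)\to h^j(V\setminus W)\to h^{j-1}(W)$ is exact.
\end{enumerate}

The next proof uses algebraic approximations of the Borel construction, as in the work of Totaro and Edidin--Graham~\cite{EG}.

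\begin{lemma}\label{unr}
We have $h^j(X)=0$ and $H^2(X,\HH^j)=0$ for all $j>0$.
\end{lemma}

\begin{proof}
Write $T=\GG_m^\rho$ and $U=\AA^2\setminus\{0\}$. For $0\le l\le\rho$, put
$$
X_l=(X\times U^l)/\GG_m^l .
$$
Here $\GG_m^l$ acts on $X$ through the first $l$ factors of $T$, and on $U^l$ by scalar multiplication in each factor. Then $X_0=X$, and $X_l$ is a locally trivial bundle over $(\PP^1)^l$ with acyclic fiber $X$. So $X_l$ has the same cohomology as $(\PP^1)^l$, and (B1) gives $h^1(X_l)=h^2(X_l)=0$.

The variety $X$ contains a $T$-stable open subset $B\times T$ with $\dim B\le2$. Hence $X_\rho$ contains the open subset $B\times U^\rho$. By (B2), the group $h^j(X_\rho)$ embeds in
$$
h^j(B\times U^\rho)=h^j(B\times\AA^{2\rho})=h^j(B),
$$
which is zero for $j\ge3$. Thus $h^j(X_\rho)=0$ for all $j>0$.

Suppose that $l\ge1$ and $h^j(X_l)=0$ for all $j>0$. The variety $X_{l-1}\times U$ is a $\GG_m$-torsor over $X_l$, that is, the complement of the zero section in a line bundle. By (B2) and (B3), there are exact sequences
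$$
h^j(X_l)\to h^j(X_{l-1})\to h^{j-1}(X_l).
$$
So $h^j(X_{l-1})=0$ for $j\ge2$, and the case $j=1$ was treated above. Descending induction on $l$ proves the first claim.

Now consider the spectral sequence (B1) for $X$. By Theorem~\ref{van}, we have $E_2^{i,j}=0$ for $i>2$. The only differential that can involve $E_2^{2,j}$ therefore comes from $E_2^{0,j+1}=0$. Hence $E_2^{2,j}$ is a subquotient of $H^{j+2}(X,\ZZ/p)=0$.
\end{proof}

\begin{lemma}\label{chow}
We have $\Pic(X)=0$ and $\CH^2(X)=0$.
\end{lemma}

\begin{proof}
By (B1) and Lemma~\ref{unr}, both groups are divisible by every prime. It remains to show that they are finitely generated.

The normal affine variety $Y=X\quot T$ is acyclic, since a quotient of an acyclic affine variety by a reductive group is acyclic~\cite{KPR}. If $\dim Y\le1$, it is a point or a line. Let $\dim Y=2$. By Luna's slice theorem, $Y$ is \'etale locally a quotient of a vector space by a diagonalizable group, so it has only cyclic quotient singularities. A normal $\QQ$-acyclic affine surface with quotient singularities is rational by the theorem of Gurjar, Pradeep and Shastri~\cite{GPS}. In all cases $X$, being birational to $Y\times T$, is rational.

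Let $\overline X$ be a smooth projective completion whose boundary $D_1\cup\cdots\cup D_m$ is a divisor with simple normal crossings. Since $\overline X$ is rational, $\Pic(\overline X)$ is finitely generated, and so is $\Pic(X)$. Moreover, the Abel--Jacobi map identifies the group $\CH^2(\overline X)_{\mathrm{hom}}$ of homologically trivial classes with the intermediate Jacobian $J^3(\overline X)$, see~\cite{BS,Mu}.

As $H^3(X,\QQ)=0$, the Gysin map $\bigoplus H^1(D_k,\QQ)\to H^3(\overline X,\QQ)$ is surjective \cite[Corollaire~8.2.8]{De}. Hence $\bigoplus\Pic^0(D_k)\to J^3(\overline X)$ is surjective, and every class in $\CH^2(\overline X)_{\mathrm{hom}}$ restricts to zero on $X$. Therefore $\CH^2(X)$ is a quotient of a subgroup of $H^4(\overline X,\ZZ)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{serre}]
Line bundles are trivial by Lemma~\ref{chow}. For rank $r\ge2$ we apply Proposition~\ref{obs}(b) to the sequence~\eqref{f2}. Cohomology in degrees above two vanishes by Theorem~\ref{van}. So it suffices to prove that
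$$
H^2(X,\bK_2^M)=0\quad\text{and}\quad H^2(X,\bK_2^{MW})=0.
$$
The first group is $\CH^2(X)$, which is zero by Lemma~\ref{chow}. For the second, let $\bI^j$ be the $j$-th power of the fundamental ideal in the Witt sheaf, and take $p=2$. By \cite{Mo2} and the Milnor conjectures~\cite{OVV,Vo}, there are exact sequences
$$
0\to\bI^3\to\bK_2^{MW}\to\bK_2^M\to0,\qquad
0\to\bI^{j+1}\to\bI^j\to\HH^j\to0 .
$$
The restriction of $\bI^j$ to $X$ is zero for $j>\dim X$. Lemma~\ref{unr} and descending induction on $j$ give $H^2(X,\bI^3)=0$. Hence $H^2(X,\bK_2^{MW})=0$.
\end{proof}

\begin{example}
For $k\ge1$, let $X$ be the smooth hypersurface
$$
x+x^2(y_1\cdots y_k)^5+z^2+t^3=0
$$
in $\AA^{k+3}$. For $k=1$ this is a Koras--Russell threefold $R$ of the third kind, which is contractible~\cite{KR}. In general, setting $y=y_1\cdots y_k$ defines a morphism $f\colon X\to R$. The divisor $H=\{y=0\}$ in $R$ is a reduced affine plane. We have $f_*\ZZ=\ZZ$, and for $q>0$ the sheaf $R^qf_*\ZZ$ is the extension by zero of a constant sheaf on $R\setminus H$. Since $H^*(R,H;\ZZ)=0$, the variety $X$ is acyclic. A diagonal torus of dimension $k$ acts effectively on $X$, with complexity two. Thus every vector bundle on $X$ is trivial.
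\end{example}

\end{document}
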